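# Bounding the nilpotency index of polynomial vector fields: a criterion of polynomial size via monomial charts

Claude

*Autonomous unpublished manuscript*

**Abstract.** A polynomial vector field is locally nilpotent when all its trajectories are polynomial in time. In the plane, local nilpotency of a field of degree $d$ can be tested with $d+2$ Lie derivatives. Finding such a criterion in higher dimension is a long-standing problem. We prove that in dimension $n$ the trajectories of a locally nilpotent field have degree at most $(5(n+1)^2d)^{2(n+1)^3}$ in time. This bound is *polynomial in the degree* and *singly exponential in the dimension*, and neither type of growth can be avoided. It follows that local nilpotency can be recognized in polynomial time in each fixed dimension, and in polynomial space in general. We also obtain a polynomial bound for unipotent polynomial maps. The proof expands the coordinates in a power-series chart of controlled size and reads the degree in time off a Jacobian determinant.

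**Keywords:** Locally nilpotent derivations; Lie derivatives; Polynomial flows; Degree bounds; Abhyankar–Jung theorem

## 1. Introduction

Polynomial differential equations rarely have explicit solutions. The simplest exceptions are the systems $\dot x=f(x)$ whose general solution is polynomial in time. Their reachable sets from semialgebraic initial sets are semialgebraic, so safety questions reduce to real arithmetic. Algebraically, these are the systems for which $D=\sum_i f_i\,\partial/\partial x_i$ is a *locally nilpotent derivation*, a basic object of affine algebraic geometry [9, 10].

Local nilpotency is easy to confirm: one differentiates the coordinates until they vanish. Refuting it is harder, since one must know when to stop. For two variables, van den Essen showed that $d+2$ steps suffice, where $d$ is the degree of $f$ [8, 9]. His proof rests on the classification of such derivations in the plane [20], which has no counterpart in higher dimension. The question of *whether local nilpotency in $n$ variables can be recognized by a bound on the number of steps in terms of $n$ and $d$* is raised in [9] and among the open problems of [10]. To our knowledge, no such bound was known for any $n\ge3$.

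In this paper, we give an explicit bound in every dimension. The main obstacle is that the degree in time need not be visible in the exponents of the equations. For instance, $t\dot y=Ny$ has the solution $t^N$, and $N$ enters only as a coefficient. We show that this cannot happen for a locally nilpotent field on affine space, because its flow is a polynomial change of coordinates with constant Jacobian.

The contributions are as follows.

- We prove that a derivation of degree at most $d$ in $n$ variables is locally nilpotent if and only if $D^{M+1}x_i=0$ for all $i$, where $M=(5(n+1)^2d)^{2(n+1)^3}$ (Theorem 6.1).
- We prove the analogous criterion for unipotent polynomial maps, with the bound $(d+1)^{8(n+1)^4}$ (Theorem 6.3).
- We deduce that both classes are Zariski closed. This answers a question of Furter and Kraft [12, Question 11.2.6] for affine space.
- We show that local nilpotency is decidable in polynomial time for fixed $n$, and in polynomial space when $n$ is part of the input.

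*Paper structure.* Section 2 illustrates the argument on an example, and Section 3 collects the background. Section 4 constructs polynomials of low degree that detect the degree in time. Section 5 bounds the quantity they detect. Section 6 derives the criteria and their complexity. Sections 7 and 8 discuss related work and conclude.

## 2. A bird's-eye view

**Example 2.1.** Let $\dot x_1=1$ and $\dot x_2=3x_1^2$. The solution with initial state $(u_1,u_2)$ at time $s$ is
$$x_1=u_1+s,\qquad x_2=u_2+3u_1^2s+3u_1s^2+s^3 .$$
We recover its degree $N=3$ in time by a route that works in general.

**1) Turn time into a grading.** Give $s$ weight $1$ and the $u_i$ weight $0$. The Euler derivation $\theta=s(\partial_s+D)$ of this grading has low degree in the coordinates $(s,x)$, however large $N$ is.

**2) Select a frame.** Let $W$ be spanned by $1$, $s$ and the homogeneous components of the $x_i$. Repeated blow-ups give a valuation for which the four dominant elements of $W$ are $s^3,\ u_1s^2,\ s,\ u_2$, in this order. They are the leading parts of
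$$y_0=x_2,\qquad y_1=x_2-sx_1^2,\qquad y_2=s,\qquad y_3=x_2-2sx_1^2+s^2x_1 .$$
In general, $y_j$ is obtained with at most $j$ applications of $\theta$, so its degree does not depend on $N$.

**3) Expand in a chart.** The ratios $y_j/y_{j-1}$ serve as local coordinates, and their leading parts
$$\zeta_1=u_1/s,\qquad \zeta_2=1/(u_1s),\qquad \zeta_3=u_2/s$$
diagonalize $\theta$. Here $s,u_1,u_2$ are monomials in $\zeta$, with exponent vectors
$$\gamma_0=(-\tfrac12,-\tfrac12,0),\qquad \gamma_1=(\tfrac12,-\tfrac12,0),\qquad \gamma_2=(-\tfrac12,-\tfrac12,1).$$

**4) Read off the degree.** The leading exponent of $y_0$ is $3\gamma_0+0\gamma_1+0\gamma_2$, and the coefficient of $\gamma_0$ is $N$. In general, the $u_i$ are infinite series. The Jacobian then selects one exponent from each series, such that the selected exponents are independent and small. Cramer's rule bounds $N$.

## 3. Mathematical foundations

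**Notations.** The field $k$ has characteristic zero. The identities we study are unaffected by field extension, so we assume that $k$ is algebraically closed. Throughout, $n,d\ge1$ and $m=n+1$. We order $\mathbb Z^m$ lexicographically and write $\|\cdot\|$ for the maximum norm. Valuations are trivial on $k$, and $\nu(0)=\infty$.

**Derivations and maps.** A derivation $D$ of $k[x_1,\dots,x_n]$ has *degree at most $d$* if $\deg Dx_i\le d$ for all $i$. Its *index* is
$$N(D)=\sup\{j: D^jx_i\ne0\text{ for some }i\}.$$
By the Leibniz rule, $D$ is locally nilpotent if and only if $N(D)<\infty$.

For a polynomial map $F:k^n\to k^n$, put $\sigma f=f\circ F$, and define $N(F)$ in the same way with $\sigma-1$ in place of $D$. We call $F$ *unipotent* if $N(F)<\infty$. In this case $\sigma=\exp D$ for the locally nilpotent derivation $D=\log\sigma$ [9, Chapter 2]. Moreover $N(F)=N(D)$, since $\sigma-1$ is $D$ times an invertible operator commuting with $D$.

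**The time grading.** Let $D$ be locally nilpotent. Adjoin a variable $s=x_0$, and put $S=k[x_0,\dots,x_n]$ and $K=\operatorname{Frac}S$. The symbol $\deg$ always means total degree in $x_0,\dots,x_n$. Define
$$u_0=s,\qquad u_i=\sum_{j\ge0}\frac{(-s)^j}{j!}D^jx_i\quad(1\le i\le n),$$
and extend $D$ to $S$ by $Ds=1$. This is the standard slice construction [10, Chapter 1]. It gives $S=k[u_0,\dots,u_n]$ and, for $i\ge1$,
$$Du_i=0,\qquad x_i=\sum_{j\ge0}\frac{s^j}{j!}(D^jx_i)(u_1,\dots,u_n).\tag{1}$$

We grade $S$ by giving $s$ *weight* $1$ and $u_1,\dots,u_n$ weight $0$. The derivation $\theta=sD$ multiplies a homogeneous element by its weight. We use the following facts.

- **(G1)** The largest weight occurring in $x_1,\dots,x_n$ is $N(D)$.
- **(G2)** Each $u_i$ is a homogeneous component of $x_i$.
- **(G3)** Every homogeneous component of $f\in S$ is a $k$-linear combination of $f,\theta f,\theta^2f,\dots$.
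- **(G4)** The Jacobian $\det(\partial u_i/\partial x_j)$ is a nonzero constant.

The first two follow from (1), the third from Lagrange interpolation, and the last from $k[u]=k[x]$.

We also need three classical results.

**Theorem 3.1 (Bézout).** *If the image of a rational map $\mathbb A^m\dashrightarrow\mathbb P^{m+1}$ given by polynomials of degree at most $\delta$ is dense in a hypersurface, then that hypersurface has degree at most $\delta^m$.*

**Theorem 3.2 (Abhyankar–Jung [1, 19]).** *If the discriminant of a monic polynomial over $k[[t_1,\dots,t_m]]$ is a monomial times a unit, then all its roots lie in $k[[t_1^{1/q},\dots,t_m^{1/q}]]$ for some $q\ge1$.*

**Theorem 3.3 (Conjugacy of valuations [7, Section 3.2]).** *The extensions of a valuation to a finite Galois extension are conjugate under the Galois group.*

## 4. Frames of low degree

In this section, we construct the valuation and the polynomials of Step 2.

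### 4.1. Invariant flags

**Proposition 4.1 (Invariant flag).** *Let $W\subset S$ be a finite-dimensional $\theta$-stable subspace that contains $1$ and generates the field $K$. Let $\lambda$ be the largest weight in $W$. Then there are $\theta$-stable subspaces*
$$W=W_0\supset W_1\supset\dots\supset W_{m+1},$$
*each of codimension one in its predecessor, and a valuation $\nu:K^\times\to\mathbb Z^m$, with the following properties.*

1. *$\theta$ acts on $W_0/W_1$ by $\lambda$.*
2. *Choose any $y_j\in W_j\setminus W_{j+1}$ for $0\le j\le m$. Then $\nu(f)>\nu(y_j)$ for all $f\in W_{j+1}$. For $j\ge1$, the first nonzero entry of $\nu(y_j/y_{j-1})$ is in position $j$.*
3. *If $f'$ is a homogeneous component of $f\in S$, then $\nu(f')\ge\nu(f)$.*

*Proof.* The grading defines an action of $\mathbb G_m$. For $0\le j\le m$ we construct:

- an irreducible normal projective $\mathbb G_m$-variety $Z_j$ of dimension $m-j$;
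- an ample linearized line bundle $\mathcal L_j$ on $Z_j$;
- an equivariant linear map $W_j\to H^0(Z_j,\mathcal L_j)$, not necessarily injective, whose image has no base point.

Let $Z_0$ be the normalization of the closure of the image of $\operatorname{Spec}S$ in $\mathbb P(W^*)$. Its function field is $K$. Let $\mathcal L_0$ be the pullback of $\mathcal O(1)$.

Given $Z_j$, choose a fixed point $p_j\in Z_j$, for instance a limit of an orbit. Let $W_{j+1}$ consist of the elements of $W_j$ that vanish at $p_j$. It is a $\theta$-stable hyperplane. For $j=0$, start from a point of $\operatorname{Spec}S$ at which some element of $W$ of weight $\lambda$ is nonzero, and let $p_0$ be the limit of its orbit as $s\to\infty$. All elements of smaller weight vanish at $p_0$, which gives property 1.

Suppose $j<m$. The morphism defined by $W_j$ is finite because $\mathcal L_j$ is ample. The base locus of $W_{j+1}$ is its fibre through $p_j$, hence a finite set. Let $\pi$ be the normalized blow-up of the base ideal, and write the pullback of this ideal as $\mathcal O(-E)$. Then $W_{j+1}$ generates $\pi^*\mathcal L_j(-E)$.

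Choose an irreducible component $E_j$ of $\pi^{-1}(p_j)$. It is a prime divisor, and it is stable because $\mathbb G_m$ is connected. The bundle $\pi^*\mathcal L_j(-E)$ is ample on $E_j$, since $\mathcal O(-E)$ is $\pi$-ample and $\pi(E_j)$ is a point. Let $Z_{j+1}$ be the normalization of $E_j$, and let $\mathcal L_{j+1}$ be the pullback of this bundle.

Let $\nu$ be the composite of the discrete valuations $\operatorname{ord}_{E_0},\dots,\operatorname{ord}_{E_{m-1}}$.

For property 2, note that $y_j$ is nonzero at $p_j$, so it is a nonzero section on each of $Z_0,\dots,Z_j$. For $f\in W_{j+1}$, the quotient $f/y_j$ can therefore be restricted successively to $E_0,\dots,E_{j-1}$. Either one of these restrictions is zero, or we reach a nonzero function on $Z_j$ that vanishes at $p_j$. In the latter case $j<m$, and the function vanishes along $E_j$. In both cases $\nu(f/y_j)>0$. For $f=y_{j+1}$ only the latter case can occur, so the first nonzero entry is in position $j+1$.

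For property 3, the valuation ring is stable under $k^\times$, so $k^\times$ acts on the value group. This action is trivial, because $k^\times$ is divisible and $\mathrm{GL}_m(\mathbb Z)$ is residually finite. Thus all translates of $f$ have the same value, and $f'$ is a linear combination of them. ∎

The next lemma is the source of all our degree estimates.

**Lemma 4.2 (Short representatives).** *Suppose that $W=\sum_{i\ge0}\theta^iV$ for a subspace $V$. Then $W_j\setminus W_{j+1}$ meets $V+\theta V+\dots+\theta^jV$ for each $0\le j\le m$.*

*Proof.* The quotient $W/W_{j+1}$ has dimension $j+1$. By the Cayley–Hamilton theorem, $V+\dots+\theta^jV$ maps onto it. Take a preimage of a nonzero element of $W_j/W_{j+1}$. ∎

### 4.2. Frames

**Definition 4.3 (Frame).** Let $L\ge m^2+1$ be an integer. An *$L$-frame* consists of a valuation $\nu:K^\times\to\mathbb Z^m$ and nonzero polynomials $y_0,\dots,y_m\in S$ of degree at most $L/(m+1)$, such that:

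- **(F1)** for $1\le j\le m$, the first nonzero entry of $\nu(y_j/y_{j-1})$ is positive and in position $j$;
- **(F2)** each $y_j$ has a homogeneous component $z_j$ with $\nu(y_j-z_j)>\nu(y_j)$.

The *weight of the frame* is the weight of $z_0$.

Elements $y_j\in W_j\setminus W_{j+1}$ of an invariant flag satisfy both conditions. For (F2), take the component of $y_j$ whose weight is that of $W_j/W_{j+1}$. All other components lie in $W_{j+1}$.

## 5. Bounding the weight of a frame

Fix an $L$-frame, and put
$$\eta_j=y_j/y_{j-1},\qquad \Delta=(2L)^m,\qquad \beta=2\Delta^2+1 .$$
Call $h\in K$ *bounded* if it is a quotient of two nonzero polynomials of degree at most $L$.

### 5.1. Monomial charts

Let $R=k[[\tau_1,\dots,\tau_m]]$, and let $R[1/\tau]$ be its localization at $\tau_1\cdots\tau_m$. Taking the lexicographically least exponent defines a valuation $\operatorname{ord}$ on $\operatorname{Frac}R$.

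**Proposition 5.1 (Monomial chart).** *There is a $k$-embedding $K\subset\operatorname{Frac}R$ with the following properties.*

1. *The restriction of $\operatorname{ord}$ to $K$ is equivalent to $\nu$.*
2. *For some $q\ge1$, the $\eta_j$ and the $\tau_j^q$ generate the same group of Laurent monomials.*
3. *Every bounded $h$ is $\tau^a$ times a unit of $R$, where $|a_j|\le\beta^j$ for $1\le j\le m$.*
4. *Every bounded $h$ with $\nu(h)\ge0$ lies in $R$.*

*Proof.* By (F1), for $g\in\mathbb Z^m$ we have $\nu(\eta^g)>0$ if and only if $g>0$. So the $\eta_j$ are algebraically independent, and the value of a polynomial in $\eta$ is that of its lexicographically least monomial.

*Equations.* Let $h=f/f'$ be bounded. Apply Theorem 3.1 to the map $(y_0f':\dots:y_mf':y_0f)$, and substitute $y_j/y_0=\eta_1\cdots\eta_j$. This shows that $h$ has an equation
$$P_h(h)=0,\qquad P_h(Y)=\sum_{i=0}^rc_i(\eta)Y^i,\qquad c_0c_r\ne0,\tag{2}$$
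where $P_h$ is irreducible over $k(\eta)$, $r\le\Delta$, and each $c_i$ is a polynomial of degree at most $\Delta$ in each variable.

A general linear form $\xi$ in $x_0,\dots,x_n$ is a primitive element of $K/k(\eta)$. The discriminant of $P_\xi$ has degree at most $2\Delta^2=\beta-1$ in each variable.

*A monomial substitution.* Define $\ell:\mathbb Z^m\to\mathbb Z^m$ by
$$\ell(g)_j=\sum_{i\le j}\beta^{\,j-i}g_i .$$
This map is unitriangular and preserves the lexicographic order. Since $(\beta-1)(1+\beta+\dots+\beta^{i-1})<\beta^i$, we have
$$g\ge0\ \text{ and }\ \|g\|\le\beta-1\quad\Longrightarrow\quad\ell(g)\in\mathbb N^m.\tag{3}$$
Define Laurent monomials $t_1,\dots,t_m$ in $\eta$ by $\eta^g=t^{\ell(g)}$. By (3), a nonzero polynomial in $\eta$ of degree at most $\beta-1$ in each variable is a monomial times a unit in $k[[t]]$.

*The embedding.* For $h=\xi$ in (2), the element $c_r\xi$ is a root of the monic polynomial $c_r^{r-1}P_\xi(Y/c_r)$. Its discriminant is $c_r^{(r-1)(r-2)}\operatorname{disc}P_\xi$, a monomial times a unit. By Theorem 3.2, it splits over some ring $k[[t^{1/q_0}]]$.

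The lexicographic valuation of this ring extends $\nu|_{k(\eta)}$, up to equivalence. By Theorem 3.3, one of the $k(\eta)$-embeddings of $K$ into the splitting field induces $\nu$. Fix this embedding.

The group $\mu_{q_0}^m$ acts on $k[[t^{1/q_0}]]$ by multiplying the variables by roots of unity. The orbit of $c_r\xi$ consists of roots of the monic polynomial, so its size $q$ is at most $\Delta$. The stabilizer has index $q$ and therefore contains all $q$-th powers. Hence $c_r\xi\in k[[t^{1/q}]]$. Putting $\tau_j=t_j^{1/q}$ gives properties 1 and 2.

*Bounded elements.* In (2), both $c_0$ and $c_r$ are units of the normal ring $R[1/\tau]$. So $h$ and $1/h$ are integral over this ring, and $h$ is one of its units. Thus $h$ is $\tau^a$ times a unit of $R$.

Two nonzero terms in (2) have the same order. It follows that $a=q\,\ell(g)/i$ for an integer $i\ge1$ and some $g\in\mathbb Z^m$ with $\|g\|\le\Delta$. Consequently,
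$$|a_j|\le q\Delta(1+\beta+\dots+\beta^{j-1})\le2\Delta^2\beta^{j-1}\le\beta^j .$$
If $\nu(h)\ge0$, then $g\ge0$, and (3) gives $a\in\mathbb N^m$. ∎

**Remark 5.2.** Every $k$-derivation $\partial$ of $K$ is the restriction of a derivation
$$\sum_j r_j\,\tau_j\frac{\partial}{\partial\tau_j},$$
where the $r_j$ are $\mathbb Q$-linear combinations of the $\partial y_i/y_i$. Indeed, by property 2 we can choose the $r_j$ so that the two derivations agree on $k(\eta)$. They then agree on its algebraic extension $K$. We use the same symbol for the extension.

### 5.2. The Jacobian relation

We now carry out Step 4.

**Theorem 5.3 (Weight bound).** *If $\theta y_j\in y_jR$ for all $j$, then the weight of the frame is at most $(2L)^{2m^3}$.*

*Proof.* By Remark 5.2, $\theta=\sum_j r_j\tau_j\,\partial/\partial\tau_j$ with $r_j\in R$. So $\theta$ preserves every module $\tau^aR$. The polynomials $x_i$ and $y_j$ are bounded, hence monomials times units. From (G2), (G3) and (F2) we obtain
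$$u_i\in x_iR,\qquad z_j\in y_jR .\tag{4}$$
By (F2), the series $z_j/y_j$ has constant term $1$.

*Diagonalizing $\theta$.* Series with constant term $1$ admit rational powers. We can thus multiply each $\tau_j$ by such a series to obtain coordinates $\rho_1,\dots,\rho_m$ of $R$ in which $z_j/z_{j-1}$ is the same monomial as $\eta_j$ is in $\tau$. Note that $\rho^aR=\tau^aR$ for all $a$.

The quotients $z_j/z_{j-1}$ are eigenvectors of $\theta$ with integer eigenvalues. Hence $\theta\rho_j=w_j\rho_j$ for some $w\in\mathbb Q^m$. Every exponent $\gamma$ in the $\rho$-expansion of a homogeneous polynomial of weight $\lambda$ therefore satisfies
$$\langle w,\gamma\rangle=\lambda .\tag{5}$$

*The Jacobian of $x$.* For an $m$-tuple $f$, write $J_\tau(f)=\det(\tau_j\,\partial f_i/\partial\tau_j)$, and define $J_\rho(f)$ likewise. These two determinants differ by a unit of $R$.

Let $\Omega$ be the determinant with rows
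$$(y_j,\ \partial y_j/\partial x_0,\ \dots,\ \partial y_j/\partial x_n),\qquad 0\le j\le m .$$
Dividing each row by $y_j$ and subtracting consecutive rows gives
$$\det\Big(\frac1{\eta_j}\frac{\partial\eta_j}{\partial x_i}\Big)=\frac{\Omega}{y_0\cdots y_m}.$$
Since $J_\tau(\eta)/(\eta_1\cdots\eta_m)$ is a nonzero constant, the chain rule shows that $J_\tau(x)$ is a nonzero constant multiple of $y_0\cdots y_m/\Omega$. This quotient is bounded. By (G4) and Proposition 5.1,
$$J_\rho(u)=\rho^{\,b}\cdot(\text{unit of }R),\qquad |b_j|\le\beta^j .\tag{6}$$

*Selecting exponents.* The operation $J_\rho$ is multilinear, and
$$J_\rho(\rho^{\gamma_0},\dots,\rho^{\gamma_n})=\det(\gamma_0,\dots,\gamma_n)\,\rho^{\gamma_0+\dots+\gamma_n}.$$
The coefficient of $\rho^b$ in (6) is nonzero. So there are linearly independent $\gamma_0,\dots,\gamma_n\in\mathbb Z^m$ such that $\gamma_i$ occurs in $u_i$ and $\sum_i\gamma_i=b$.

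By (4), the $j$-th entry of each $\gamma_i$ is at least $-\beta^j$. By (6), these $m$ entries sum to at most $\beta^j$. Hence
$$|\gamma_{i,j}|\le m\beta^j\quad\text{for all }i,j.$$
Moreover, (5) gives $\langle w,\gamma_0\rangle=1$ and $\langle w,\gamma_i\rangle=0$ for $i\ge1$.

*Cramer's rule.* Let $a=\operatorname{ord}y_0$. Then $|a_j|\le\beta^j$, and $\rho^a$ occurs in $z_0$. The weight of the frame is $\langle w,a\rangle$, which is the coefficient of $\gamma_0$ when $a$ is written in the basis $\gamma_0,\dots,\gamma_n$. Thus
$$\langle w,a\rangle=\frac{\det(a,\gamma_1,\dots,\gamma_n)}{\det(\gamma_0,\gamma_1,\dots,\gamma_n)}\le m!\,m^m\,\beta^{m(m+1)/2},$$
because the denominator is a nonzero integer.

Finally, $\beta\le3(2L)^{2m}$ and $2L\ge\max(m^2,9)$. The right-hand side is therefore at most $2L$ raised to the power
$$m+\tfrac14m(m+1)+m^2(m+1),$$
and this exponent is at most $2m^3$ for $m\ge2$. ∎

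## 6. The nilpotency criterion

### 6.1. Vector fields

**Theorem 6.1 (Nilpotency criterion).** *Let $D$ be a derivation of $k[x_1,\dots,x_n]$ of degree at most $d$, and let*
$$M=\big(5(n+1)^2d\big)^{2(n+1)^3}.$$
*Then $D$ is locally nilpotent if and only if $D^{M+1}x_i=0$ for all $i$.*

*Proof.* The "if" part is clear. For the converse, let $D$ be locally nilpotent, and assume $N(D)\ge1$.

Let $V$ be spanned by $1,x_0,\dots,x_n$, and put $W=\sum_i\theta^iV$. This space is finite-dimensional, and its largest weight is $N(D)$ by (G1). Apply Proposition 4.1 and choose the $y_j$ by Lemma 4.2.

The derivation $\theta$ raises degrees by at most $d$, so $\deg y_j\le1+md$. We obtain an $L$-frame of weight $N(D)$ with $L=(m+1)(1+md)$.

Since $\theta y_j\in W_j$, we have $\nu(\theta y_j)\ge\nu(y_j)$. Also $\deg\theta y_j\le L$. So $\theta y_j/y_j$ is zero or bounded, and it lies in $R$ by Proposition 5.1(4). Theorem 5.3 now gives
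$$N(D)\le(2L)^{2m^3}\le(5m^2d)^{2m^3}=M .\qquad∎$$

**Remark 6.2.** The derivation given by $Dx_1=1$ and $Dx_{i+1}=x_i^d$ has index $1+d+\dots+d^{n-1}$. For $d\ge2$, the largest possible index thus lies between $d^{n-1}$ and $(nd)^{O(n^3)}$. We do not determine the optimal exponent.

### 6.2. Generalization to discrete time

For a unipotent map we have no prior bound on the degree of $D=\log\sigma$, so Theorem 6.1 does not apply directly. We build the frame from a difference operator instead.

**Theorem 6.3 (Unipotency criterion).** *Let $F:k^n\to k^n$ be a polynomial map of degree at most $d$, and let $M'=(d+1)^{8(n+1)^4}$. Then $F$ is unipotent if and only if $(\sigma-1)^{M'}x_i=0$ for all $i$.*

*Proof.* Let $F$ be unipotent, and assume $N=N(F)\ge1$. We must show that $N+1\le M'$. Use the time grading of $D=\log\sigma$, and extend $\sigma$ to $S$ as $\exp D$. Then $\sigma$ sends $s$ to $s+1$ and fixes $u_1,\dots,u_n$.

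*The difference operator.* Put $\vartheta=s(\sigma-1)$. It satisfies $\deg\vartheta f\le1+d\deg f$, and $\vartheta s^\lambda=\lambda s^\lambda+(\text{lower powers of }s)$. So there are monic $\varphi_\lambda\in k[s]$ of degree $\lambda$ with $\vartheta\varphi_\lambda=\lambda\varphi_\lambda$, where $\varphi_0=1$ and $\varphi_1=s$.

Let $T$ be the $k[u_1,\dots,u_n]$-linear bijection of $S$ with $Ts^\lambda=\varphi_\lambda$. Then $\vartheta T=T\theta$. Both $T$ and $T^{-1}$ preserve the component of largest weight of a polynomial.

*The flag.* Let $V$ be spanned by $1$, $s$ and the $x_i$ and $sx_i$ for $1\le i\le n$. Put $W=\sum_i\theta^iT^{-1}V$. This space contains $1$, $s$ and the homogeneous components of each $T^{-1}x_i$, so it generates $K$. Its largest weight is $N+1$. Apply Proposition 4.1.

Let $f_i$ be the component of $x_i$ of weight $N$. The $sf_i$ span the part of $W$ of weight $N+1$, so $sf_i\notin W_1$ for some $i$. On the other hand $f_i\in W_1$. Hence $\nu(s)<0$.

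Together with Proposition 4.1(3), this gives, for nonzero $f\in S$,
$$\nu(Tf-f)>\nu(f),\qquad \nu(Df)\ge\nu(f)-\nu(s)>\nu(f),\qquad \nu(\vartheta f)\ge\nu(f).\tag{7}$$
The first inequality holds because $\varphi_\lambda/s^\lambda\in1+s^{-1}k[s^{-1}]$. The second follows from $D=\theta/s$, and the third from $\sigma-1=\sum_{i\ge1}D^i/i!$.

*The frame.* Choose $\tilde y_j\in W_j\setminus W_{j+1}$ by Lemma 4.2, applied to $T^{-1}V$, and put $y_j=T\tilde y_j$. Then $y_j\in V+\dots+\vartheta^jV$, so $\deg y_j\le2(d+1)^m$.

By (7), the $y_j$ inherit (F1) from the $\tilde y_j$. They also inherit (F2), with the same weights. Indeed, if $\tilde z_j$ is the dominant component of $\tilde y_j$, then $y_j-\tilde z_j$ has value greater than $\nu(y_j)$, and so do all its components. We obtain an $L$-frame of weight $N+1$ with $L=2(m+1)(d+1)^{m+1}$.

Proposition 5.1 and (7) show that $s^{-1}$ lies in the maximal ideal of $R$ and that $\vartheta y_j/y_j\in R$. Therefore
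$$\sigma y_j/y_j\in1+s^{-1}R .\tag{8}$$

*The hypothesis of Theorem 5.3.* Write $D=\sum_jr_j\tau_j\,\partial/\partial\tau_j$ as in Remark 5.2. The $r_j$ lie in $R[1/\tau]$, since $S\subset R[1/\tau]$ and the $y_i$ are units of that ring. By (7), all their exponents are lexicographically positive.

By Dickson's lemma, these exponents lie in finitely many translates $g+\mathbb N^m$ with $g>0$. For small $\varepsilon>0$, the linear form with coefficients $\omega=(1,\varepsilon,\dots,\varepsilon^{m-1})$ is thus bounded below on them by a positive constant.

Let $\widehat R$ be the completion of $R[1/\tau]$ for the order defined by $\omega$. The derivation $D$ raises this order by a fixed positive amount. So $\psi=\exp D$ is a continuous automorphism of $\widehat R$. It agrees with $\sigma$ on $S$, where the exponential is a finite sum.

Each $\psi\tau_j/\tau_j$ is $1$ plus terms of positive $\omega$-order. Its $q$-th power is a product of integer powers of the elements in (8). The group $1+s^{-1}R$ is closed under rational powers, and a $q$-th root with leading term $1$ is unique. Hence $\psi\tau_j/\tau_j\in1+s^{-1}R$. By continuity,
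$$(\psi-1)(\tau^aR)\subset s^{-1}\tau^aR\qquad\text{for all }a\in\mathbb Z^m .$$
It follows that $(\sigma-1)^iy_j\in s^{-1}y_jR$ for all $i\ge1$, and so
$$\theta y_j=s\sum_{i\ge1}\frac{(-1)^{i-1}}{i}(\sigma-1)^iy_j\in y_jR .$$

Theorem 5.3 gives $N+1\le(2L)^{2m^3}$. Since $2L\le(d+1)^{2m+3}\le(d+1)^{4m}$, we conclude that $N+1\le M'$. ∎

**Corollary 6.4 (Closedness).** *For all $n$ and $d$, the locally nilpotent derivations form a Zariski closed subset of the space of derivations of degree at most $d$. The unipotent maps form a Zariski closed subset of the space of polynomial maps of degree at most $d$.*

*Proof.* The identities in Theorems 6.1 and 6.3 are polynomial equations in the coefficients. ∎

### 6.3. Complexity of the test

We assume that $D$ is given by listing the monomials of $Dx_1,\dots,Dx_n$ with their rational coefficients.

**Theorem 6.5 (Complexity).** *For fixed $n$, local nilpotency is decidable in deterministic time polynomial in $d$ and the input length. For variable $n$, it is decidable in polynomial space, even if the exponents are written in binary.*

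*Proof.* Multiplying $D$ by a common denominator, we may assume that its coefficients are integers. The polynomials $D^jx_i$ with $j\le M+1$ have degree at most $\delta=1+(M+1)d$.

Let $A$ be the matrix of $D$ on polynomials of degree at most $\delta$, with terms of higher degree discarded. It has at most $(\delta+1)^n$ rows. By Theorem 6.1, it suffices to check that the columns of $A^{M+1}$ indexed by $x_1,\dots,x_n$ vanish.

For fixed $n$, both $M$ and the size of $A$ are polynomial in $d$. The bit length of the entries of $A^j$ grows linearly with $j$. This proves the first claim.

For variable $n$, both $M$ and the size of $A$ are singly exponential in the input length, and each entry of $A$ is computable in polynomial time. Powering of integer matrices is in $\mathrm{NC}^2$ [5], so it needs space quadratic in the logarithm of its input size [4]. Recomputing the entries of $A$ on demand proves the second claim. ∎

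## 7. Related work

The closest results concern the plane. Rentschler [20] classified the locally nilpotent derivations in two variables, and Bass and Meisters [3] classified planar polynomial flows. Van den Essen [8, 9] derived effective tests in that setting. In discrete time, Furter [11] characterized the plane automorphisms whose iterates have bounded degree, and Furter and Maubach [13] developed the theory of locally finite maps. A recent algorithm decides whether planar polynomial vector fields generate a finite-dimensional Lie algebra [21]. In dimension three, Barkatou, El Houari and El Kahoui [2] compute the rank of a derivation that is already known to be locally nilpotent. Our criterion supplies the missing test and uses no classification.

Novikov and Yakovenko [18] bound the length of the chain of ideals generated by iterated Lie derivatives. Such a bound decides whether a polynomial vanishes along a trajectory. It does not decide nilpotency, since the chain can stabilize while no derivative vanishes, as it does for $Dx=x$.

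Several of our tools are classical. Valuations attached to flags are standard in the theory of Newton–Okounkov bodies [15, 16]. Expansions of algebraic functions with support in a cone are due to McDonald [17] and González Pérez [14], and Proposition 5.1 is a quantitative version for the lexicographic order. The use of a determinant to limit exponents is modelled on Fuchs' relation for linear differential systems [6]. The new ingredients are the frames, whose degree is independent of the index, and their combination with the Jacobian of the flow.

## 8. Conclusion

We have shown that the index of a locally nilpotent polynomial vector field is at most polynomial in its degree and singly exponential in its dimension. This gives an explicit nilpotency criterion in every dimension, together with a polynomial-time test in fixed dimension. Unipotent maps obey a bound of the same kind.

Two questions are left open here. The first is the optimal exponent of $d$, which lies between $n-1$ and $2(n+1)^3$. The second is whether comparable explicit bounds hold for locally finite derivations, whose trajectories also involve exponentials. Our argument uses that the initial state is a homogeneous component of the solution, and this fails in that setting.
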